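\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{remark}[theorem]{\bf Remark}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\cO{{\mathcal O}}
\def\cZ{{\mathcal Z}}
\def\id{\mathrm{id}}

\title{Zariski dense orbits for H\'enon--Sibony maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a H\'enon--Sibony map of $\C^k$. We prove that almost every point of $\Q^k$ has a Zariski dense orbit, which settles the Zariski dense orbit conjecture for these maps in every dimension. The main step is a rigidity property: the points at infinity of all the proper periodic subvarieties of $f$ lie in a single hypersurface of the hyperplane at infinity.
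\end{abstract}

\maketitle

\noindent \textbf{Mathematics~Subject~Classification~(2020): 37P55, 37F80, 14R10}

\section{Introduction}

Let $f$ be a polynomial automorphism of $\C^k$ of degree $d\geq 2$, and let $\delta$ be the degree of $f^{-1}$. Write $F_+$ and $F_-$ for the homogeneous parts of top degree of $f$ and $f^{-1}$. Their zero sets $I^+$ and $I^-$ in the hyperplane at infinity $H\subset \P^k$ are the indeterminacy sets of $f$ and $f^{-1}$. When these two sets are disjoint, $f$ is a regular automorphism in the sense of Sibony \cite{Sibony}, also called a \emph{H\'enon--Sibony map}. There are then positive integers $s$ and $t$ with
\[
s+t=k,\qquad \dim I^-=s-1,\qquad \dim I^+=t-1,\qquad d^s=\delta^t .
\]
Basic examples are the maps $(x,y)\mapsto (P(x)+y,x)$ of $\C^s\times\C^s$, where $P$ is a polynomial map of degree at least $2$ that extends to an endomorphism of $\P^s$. For $s=1$, these are H\'enon maps. The definition makes sense over any algebraically closed field.

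The \emph{Zariski dense orbit conjecture} was formulated by Medvedev and Scanlon \cite{MS} and by Amerik, Bogomolov and Rovinsky \cite{ABR}, after a conjecture of Zhang \cite{Zhang}. It concerns a dominant rational self-map of a variety over an algebraically closed field $\mathbf{k}$ of characteristic zero. It predicts that, unless a nonconstant rational function is invariant, some $\mathbf k$-point has a well-defined and Zariski dense forward orbit. Over $\C$, this is a theorem of Amerik and Campana \cite{AC}: it is enough to avoid countably many proper subvarieties. The difficulty is that countably many subvarieties may contain all the points defined over $\overline{\Q}$.

The conjecture is known for coordinatewise polynomial maps \cite{MS}, for regular self-maps of abelian and semiabelian varieties \cite{GSc,GSa}, and, by the work of Xie, for endomorphisms of the affine plane and of projective surfaces \cite{XieA2,XieSurf}. For H\'enon maps it follows from the absence of invariant algebraic curves \cite{BS}. In higher dimension, Matsuzawa and Wang \cite{MW} treat the maps whose first dynamical degree exceeds all the others, and Matsuzawa and Xie \cite{MX} the birational maps whose first dynamical degree exceeds the third. Applied to a H\'enon--Sibony map or to its inverse, these results cover the cases $s=1$ and $s=k-1$. One also gets a dense orbit from a periodic point with multiplicatively independent multipliers \cite{ABR}, but there is no such point when the Jacobian is a root of unity. Already for $k=4$ and $s=2$, a H\'enon--Sibony map can have invariant surfaces of unbounded degree whose union is Zariski dense (see Section~\ref{sec6}).

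We prove the conjecture for all H\'enon--Sibony maps, and we find the dense orbits among the rational points. Recall that the height of $(a_1/a_0,\dots,a_k/a_0)\in\Q^k$, where $a_0,\dots,a_k$ are integers without common factor, is $\max_i|a_i|$.

\begin{theorem}\label{tm_main}
Let $f$ be a H\'enon--Sibony map of $\C^k$. Among the points of $\Q^k$ of height at most $T$, the proportion of those whose forward orbit is Zariski dense tends to $1$ as $T\to\infty$. In particular, the Zariski dense orbit conjecture holds for H\'enon--Sibony maps over every algebraically closed field of characteristic zero.
\end{theorem}

This is deduced from a geometric statement. The periodic subvarieties may be Zariski dense in $\C^k$, but their points at infinity are never Zariski dense in $H$.

\begin{theorem}\label{tm_rigid}
Let $f$ be a H\'enon--Sibony map of $\C^k$. There is a nonconstant homogeneous polynomial $Q$ on $\C^k$ with the following property. If $Z\subsetneq \C^k$ is Zariski closed and $f^n(Z)=Z$ for some $n\geq1$, then $Q$ vanishes on $\overline Z\cap H$.
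\end{theorem}

The polynomial $Q$ tells where to look for dense orbits. For instance, if $u\in\Z^k$ and $Q(u)\neq0$, then the orbit of $u/p$ is Zariski dense for all but finitely many primes $p$. Theorem~\ref{tm_main} also passes to products with arbitrary maps.

\begin{corollary}\label{cor_product}
Let $\mathbf k$ be an algebraically closed field of characteristic zero, $f$ a H\'enon--Sibony map over $\mathbf k$, and $g$ a dominant rational self-map of an irreducible variety over $\mathbf k$. If $g$ has a $\mathbf k$-point with a Zariski dense orbit, then so does $f\times g$. In particular, the conjecture holds for every finite product of H\'enon--Sibony maps.
\end{corollary}

The strategy resembles that of Vigny \cite[Section 4]{Vigny}, who proved that two H\'enon--Sibony maps with the same forward Julia set have a common iterate. He rules out a certain invariant fibration by estimating the entropy of its base in two ways. Since the base has dimension less than $k$, playing the degree $d$ against the degree $\delta$ shows that its entropy is not maximal, while the geometry of the situation shows that it is. We make the same comparison for an invariant subvariety $Z$ instead of a quotient, and we read the entropy at infinity, by counting preimages under the endomorphism $\varphi$ that $f$ induces on $I^-$.

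In Section~\ref{sec2}, we prove the upper bound. Comparing $d$ and $\delta$ determines the dimensions of the sets $\overline Z\cap I^\pm$. If $Z\neq\C^k$, it follows that $\varphi$ has, on average, degree at most $d^{s-2}$ on $\overline Z\cap I^-$, whereas it has degree $d^{s-1}$ on $I^-$.

In Section~\ref{sec3}, we prove the lower bound. In \cite{Vigny} the corresponding step rests on the rigidity of the Green currents, and we need a different argument. After resolving an iterate of $f$, we find a family of exceptional curves parametrized by $I^+\times I^-$. The dimension count of Section~\ref{sec2} forces $Z$ to contain every general curve of the family that it meets. As a result, $\overline Z\cap I^-$ contains a definite proportion of the fibers of $\varphi^n$ over the corresponding points.

In Section~\ref{sec4}, the two bounds show that the orbit of $Z$ must often visit a fixed proper subvariety of $I^+\times I^-$, and a recurrence argument yields Theorem~\ref{tm_rigid}. In Section~\ref{sec5}, we show that this theorem survives reduction modulo a prime, uniformly in $Z$, and we deduce Theorem~\ref{tm_main} and Corollary~\ref{cor_product}. Section~\ref{sec6} illustrates the results on a map of $\C^4$.

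\section{Preliminary facts on invariant subvarieties}\label{sec2}

From now on, $f$ is a H\'enon--Sibony map of $\C^k$, and topological terms refer to the Zariski topology. We use the following standard facts, see \cite[Chapter 2]{Sibony} and \cite[Section 5.5]{DS}. The sets $I^\pm$ are irreducible. For $n\geq1$, the maps $f^n$ and $f^{-n}$ have degrees $d^n$ and $\delta^n$ and indeterminacy sets $I^+$ and $I^-$. The restrictions of $f$ and $f^{-1}$ to $H$ are surjective morphisms
\[
\alpha: H\setminus I^+\to I^- \quad\text{and}\quad \beta: H\setminus I^-\to I^+ ,
\]
given by $F_+$ and $F_-$. We set $\varphi:=\alpha|_{I^-}$ and $\psi:=\beta|_{I^+}$. These are finite surjective endomorphisms of $I^-$ and $I^+$, which multiply the hyperplane class by $d$ and by $\delta$. Hence, for every irreducible closed subset $W\subset I^-$,
\begin{equation}\label{eq_degree}
\deg(\varphi^n|_W)\cdot\deg \varphi^n(W)=d^{\,n\dim W}\deg W .
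\end{equation}
In particular, $\varphi$ has degree $d^{s-1}$.

For a closed subset $Y\subset H$, let $\widehat Y\subset\C^k$ be the cone over $Y$, the cone over the empty set being $\{0\}$. The morphism
\[
\Phi:=(F_-,F_+):\C^k\to \widehat{I^+}\times\widehat{I^-}
\]
is finite, because its components are homogeneous and have no common zero besides the origin. It is surjective, because its target is irreducible of dimension $k$.

By an \emph{invariant subvariety} we mean a closed subset $Z\subset\C^k$ of pure dimension, possibly reducible, such that $f(Z)=Z$. We write
\[
\partial Z:=\overline Z\cap H \quad\text{and}\quad Z^\pm:=\overline Z\cap I^\pm .
\]
Since $f^{\pm1}$ maps $\overline Z\setminus I^\pm$ into $\overline Z$, we have
\begin{equation}\label{eq_cone}
\Phi(\widehat{\partial Z})\subset \widehat{Z^+}\times\widehat{Z^-}.
\end{equation}
The next lemma is the counterpart, for subvarieties, of the upper bound on entropy in \cite[Section 4]{Vigny}.

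\begin{lemma}\label{lem_dim}
Let $Z$ be an invariant subvariety of dimension $m\geq1$. Then $Z^+$ and $Z^-$ are nonempty and
\[
\dim Z^+=\frac{mt}{k}-1,\qquad \dim Z^-=\frac{ms}{k}-1,\qquad \dim (Z^+\times Z^-)=m-2.
\]
For every irreducible component $Y$ of $\partial Z$, there are irreducible components $W_Y^\pm$ of $Z^\pm$, of maximal dimension, such that $\Phi(\widehat Y)=\widehat{W_Y^+}\times\widehat{W_Y^-}$.
\end{lemma}

\begin{proof}
Set $j:=\dim\widehat{Z^-}\leq m$. We first show that $j\leq ms/k$, and for this we may assume $j\geq1$. Let $W$ be a component of $Z^-$ of dimension $j-1$. Choose successively homogeneous polynomials $P_1,\dots,P_{m-j}$ that vanish on $W$ and cut $\partial Z$ down to dimension $j-1$. They cut $\overline Z$ along a set of pure dimension $j$ with no component in $H$. Let $\overline V$ be a component of this set that contains $W$, and let $V$ be its affine part.

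The variety $f^n(V)$ is a component of $Z\cap\bigcap_i\{P_i\circ f^{-n}=0\}$. By B\'ezout's inequality \cite[Example 12.3.1]{Fulton}, there is a constant $C$ such that
\[
\deg f^n(V)\leq C\,\delta^{n(m-j)}\qquad\text{for all } n\geq1 .
\]
For a lower bound, take a birational morphism $V'\to\overline V$, with $V'$ normal and projective, such that $f^n$ induces a morphism $h:V'\to\P^k$. Let $D$ be a prime divisor of $V'$ that dominates $W$. Near $I^-$, the map $f^n$ is regular and $(f^n)^*H=d^nH$. So $D$ has multiplicity at least $d^n$ in the effective and nef divisor $h^*H$. Moreover $h|_D$ factors through $\varphi^n|_W$, so that $D\cdot(h^*H)^{j-1}\geq d^{n(j-1)}$. As $h$ is birational onto its image,
\[
\deg f^n(V)=(h^*H)^j\geq d^n\,D\cdot(h^*H)^{j-1}\geq d^{nj}.
\]
Letting $n\to\infty$ gives $d^j\leq\delta^{m-j}$. Since $d^s=\delta^t$, this means $j\leq ms/k$. In the same way, $\dim\widehat{Z^+}\leq mt/k$.

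Now let $Y$ be a component of $\partial Z$. By \eqref{eq_cone}, $\Phi(\widehat Y)$ is an irreducible closed subset of dimension $m$ in $\widehat{Z^+}\times\widehat{Z^-}$, and this product has dimension at most $m$. So both inequalities are equalities, and $\Phi(\widehat Y)$ is a component of maximal dimension of the product.
\end{proof}

\begin{remark}\normalfont
The lemma shows that $k$ divides $ms$. When $s$ and $k$ are coprime, every infinite orbit is therefore Zariski dense. The rest of the paper is needed for the case $\gcd(s,k)>1$.
\end{remark}

For $n\geq0$, let $\Gamma_n(Z)\subset\P^k\times\P^k$ be the closure of $\{(z,f^{n+1}(z))\,;\,z\in Z\}$. We write $\Gamma_n:=\Gamma_n(\C^k)$ and we denote by $\pi_0,\pi_1:\Gamma_n\to\P^k$ the two projections. They are the blow-ups of the base ideals of $f^{n+1}$ and of its inverse. Consequently, \emph{each of the sets $\pi_0^{-1}(I^+)$ and $\pi_1^{-1}(I^-)$ is the support of an effective Cartier divisor of $\Gamma_n$.}

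We call \emph{cycle} a periodic sequence $(W_i^+\times W_i^-)_{i\in\Z}$ of irreducible closed subsets of $I^+\times I^-$ such that
\[
\psi(W^+_{i+1})=W^+_i\quad\text{and}\quad\varphi(W_i^-)=W^-_{i+1}\qquad\text{for all } i.
\]

\begin{lemma}\label{lem_cycle}
Let $Z$ be an invariant subvariety of dimension $m\geq1$.
\begin{enumerate}
\item The sets $Z^+$ and $Z^-$ have pure dimension, and their irreducible components are permuted by $\psi$ and $\varphi$ respectively. Thus each component $Y$ of $\partial Z$ determines a unique cycle $(W^+_{Y,i}\times W^-_{Y,i})_{i\in\Z}$ of components of $Z^+\times Z^-$ with $W^\pm_{Y,0}=W_Y^\pm$.
\item For all $Y$, all $i\in\Z$ and all $n\geq0$, we have $W^+_{Y,i+1}\times W^-_{Y,i+n}\subset\Gamma_n(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_dim}, no component $Y$ of $\partial Z$ is contained in $I^+$. Let $Y_n$ be the closure of the graph of $\varphi^n\circ\alpha$ over $Y\setminus I^+$.

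The set $\Gamma_n(Z)\cap\pi_1^{-1}(I^-)$ has pure dimension $m-1$. Its intersection with $\pi_0^{-1}(I^+)$ lies in $Z^+\times Z^-$, which has dimension $m-2$. The remaining part is the graph of $\varphi^n\circ\alpha$ over $\partial Z\setminus I^+$. Hence
\begin{equation}\label{eq_Yn}
\Gamma_n(Z)\cap\pi_1^{-1}(I^-)=\bigcup_Y Y_n .
\end{equation}
Applying $\pi_1$, we get $Z^-=\bigcup_Y\varphi^n(W_Y^-)$. For $n=0$ this shows that $Z^-$ has pure dimension, and for $n=1$ that $\varphi(Z^-)=Z^-$. The same argument applies to $f^{-1}$, so (1) is proved.

Each $Y$ meets $I^+$. Otherwise $\alpha$ would be finite on $Y$, whereas $\dim W_Y^-<m-1$. So $Y_n\cap\pi_0^{-1}(I^+)$ is nonempty, of pure dimension $m-2$. It is contained in
\[
\bigl(Z^+\cap\psi^{-1}(W^+_{Y,0})\bigr)\times W^-_{Y,n}.
\]
By (1), the only irreducible closed subset of dimension $m-2$ of this product is $W^+_{Y,1}\times W^-_{Y,n}$. Together with \eqref{eq_Yn}, this gives
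\begin{equation}\label{eq_link}
\Gamma_n(Z)\cap(I^+\times I^-)=\bigcup_Y W^+_{Y,1}\times W^-_{Y,n}.
\end{equation}
Writing \eqref{eq_link} with $n=0$, once for $f$ and once for $f^{-1}$, we obtain
\[
\bigcup_Y W^+_{Y,1}\times W^-_{Y,0}=\bigcup_Y W^+_{Y,0}\times W^-_{Y,-1}.
\]
So for every $Y$ there is a component $Y'$ with $W^\pm_{Y',i}=W^\pm_{Y,i+1}$ for all $i$. As cycles are periodic, every shift of the cycle of $Y$ is the cycle of some component of $\partial Z$. Now (2) follows from \eqref{eq_link}.
\end{proof}

\section{Invariant subvarieties contain many preimages at infinity}\label{sec3}

This section is devoted to the following lower bound. What matters is that $N$ does not depend on $n$ and that $U_n$ does not depend on $Z$.

\begin{proposition}\label{prop_preimages}
There are an integer $N\geq1$ and, for each $n\geq1$, a dense open subset $U_n\subset I^+\times I^-$ with the following property. If $Z$ is an invariant subvariety of positive dimension and $(b,a)\in U_n\cap\Gamma_n(Z)$, then
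\[
\#\bigl(Z^-\cap\varphi^{-n}(a)\bigr)\geq \frac{d^{\,n(s-1)}}{N}.
\]
\end{proposition}

We first define $N$. Let $H^\flat$ be the normalization of the closure of the graph of $\beta$. Only finitely many prime divisors $R$ of $H^\flat$ are mapped onto $I^-$ by the projection $H^\flat\to H$. For each of them, the algebraic closure of $\C(I^-)$ in $\C(R)$ is a finite extension of $\C(I^-)$. We take for $N$ a common bound for the degrees of these extensions.

Now fix $n\geq1$, and identify $\C^k$ with an open subset of $\Gamma_n$ by means of $\pi_0$. The open set $\Gamma^\circ:=\Gamma_n\setminus(I^+\times I^-)$ is covered by the two charts
\[
\pi_0^{-1}(\P^k\setminus I^+)\simeq\P^k\setminus I^+\quad\text{and}\quad\pi_1^{-1}(\P^k\setminus I^-)\simeq\P^k\setminus I^- .
\]
It is smooth, and $\Gamma^\circ\setminus\C^k$ is the disjoint union of a copy of $H\setminus I^+$ and a copy of $H\setminus I^-$. For $0\leq j\leq n+1$, the map $f^j$ extends to a morphism $\Gamma^\circ\to\P^k$. By Hironaka's theorem, there are a smooth projective variety $M$ and a birational morphism $\rho:M\to\Gamma_n$, which is an isomorphism over $\Gamma^\circ$, such that:
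\begin{itemize}
\item for $0\leq j\leq n+1$, the map $f^j$ extends to a morphism $f_j:M\to\P^k$, so that $\rho=(f_0,f_{n+1})$;
\item $E:=\rho^{-1}(I^+\times I^-)$ is a divisor, and $M\setminus\C^k=H_0\cup H_1\cup E$ has simple normal crossings, where $H_0$ and $H_1$ are the closures of the above copies of $H\setminus I^+$ and $H\setminus I^-$.
\end{itemize}
By density, we have $f_1(H_0)\subset I^-$, $f_n(H_1)\subset I^+$, and
\begin{equation}\label{eq_factor}
f_{n+1}=\varphi^n\circ f_1\ \text{ on } H_0,\qquad f_0=\psi^n\circ f_n\ \text{ on } H_1 .
\end{equation}
For an invariant subvariety $Z$, let $\widetilde Z$ denote its closure in $M$.

\begin{lemma}\label{lem_saturated}
There is a dense open subset $U'\subset I^+\times I^-$ such that, for every $u\in U'$ and every invariant subvariety $Z$ of positive dimension, $\widetilde Z\cap\rho^{-1}(u)$ is a union of connected components of $\rho^{-1}(u)$.
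\end{lemma}

\begin{proof}
The components $E_1,\dots,E_r$ of $E$ are smooth of dimension $k-1$, and $I^+\times I^-$ has dimension $k-2$. By generic smoothness, there is a dense open set $U'$ such that, for $u\in U'$, each $E_j\cap\rho^{-1}(u)$ is a smooth curve, possibly empty or disconnected.

Let $m:=\dim Z$ and let $\xi\in\widetilde Z\cap E_j$ be a point above $u\in U'$. The divisor $E_j$ is Cartier and contains no component of $\widetilde Z$, so $\widetilde Z\cap E_j$ has pure dimension $m-1$. Its image by $\rho$ lies in $Z^+\times Z^-$, which has dimension $m-2$ by Lemma~\ref{lem_dim}. Hence $\widetilde Z\cap E_j\cap\rho^{-1}(u)$ has positive dimension at $\xi$, and it contains the unique component through $\xi$ of the smooth curve $E_j\cap\rho^{-1}(u)$. This shows that $\widetilde Z$ contains every irreducible component of $\rho^{-1}(u)$ that it meets.
\end{proof}

\begin{lemma}\label{lem_count}
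There is a dense open subset $U''\subset I^+\times I^-$ such that, for every $u\in U''$ and every connected component $\Lambda$ of $\rho^{-1}(u)$, the morphism $f_1$ takes at least $d^{\,n(s-1)}/N$ values on $\Lambda\cap H_0$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the normalization of $\Gamma_n$, let $\nu:M\to\Gamma'$ be the induced morphism, and let $\Sigma\subset\Gamma'$ be the preimage of $I^+\times I^-$. By Zariski's main theorem, the connected components of the fibers of $\rho$ are the fibers of $\nu$. The set $\Sigma$ is finite over $I^+\times I^-$, so $\dim\Sigma\leq k-2$.

The preimage of $\pi_1^{-1}(I^-)$ in $\Gamma'$ is the support of an effective Cartier divisor, so it has pure dimension $k-1$. It is the union of $\Sigma$ and of the copy of $H\setminus I^+$, hence it equals $\nu(H_0)$. This proves that $\Sigma\subset\nu(H_0)$. Likewise, $\Sigma\subset\nu(H_1)$.

Let $S$ be a component of $\Sigma$ of dimension $k-2$. It maps onto $I^+\times I^-$. By the previous paragraph, there are components $R_0$ of $H_0\cap E$ and $R_1$ of $H_1\cap E$ with $\nu(R_0)=\nu(R_1)=S$. Both have dimension $k-2$, so they are generically finite over $S$. We use $\pi_1$ to view $\mathbb K:=\C(I^-)$ as a subfield of $\C(S)$, and we let $\mathbb L$ be the algebraic closure of $\mathbb K$ in $\C(S)$.

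We bound $[\mathbb L:\mathbb K]$ using $R_1$. Since $H_1$ is smooth, $(f_{n+1},f_n)$ induces a birational morphism $H_1\to H^\flat$, and $\rho|_{H_1}$ factors through it by \eqref{eq_factor}. As $\dim\rho(R_1)=k-2$, this morphism does not contract $R_1$. Because $H^\flat$ is normal, $R_1$ is mapped birationally onto one of the divisors $R$ in the definition of $N$. From $\mathbb K\subset\C(S)\subset\C(R_1)=\C(R)$, we get $[\mathbb L:\mathbb K]\leq N$.

We now use $R_0$. By \eqref{eq_factor}, $f_1:R_0\to I^-$ is surjective, and the subfield $f_1^*\C(I^-)$ of $\C(R_0)$ is an extension of $\mathbb K$ of degree $\deg\varphi^n=d^{\,n(s-1)}$. Let $\theta$ be a primitive element of this extension. The coefficients of the minimal polynomial of $\theta$ over $\C(S)$ are algebraic over $\mathbb K$, so they belong to $\mathbb L$. Therefore
\[
[\C(S)(\theta):\C(S)]=[\mathbb L(\theta):\mathbb L]\geq\frac{[\mathbb K(\theta):\mathbb K]}{[\mathbb L:\mathbb K]}\geq\frac{d^{\,n(s-1)}}{N}.
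\]
It follows that $\theta$, and hence $f_1$, takes at least $d^{\,n(s-1)}/N$ values on $R_0\cap\nu^{-1}(\sigma)$ for all $\sigma$ in a dense open subset of $S$.

The points of $\Sigma$ lying in none of these open subsets are contained in a closed set of dimension less than $k-2$. We take for $U''$ the complement of its image.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_preimages}]
Set $U_n:=U'\cap U''$ and let $u=(b,a)$ be a point of $U_n\cap\Gamma_n(Z)$. Since $\rho(\widetilde Z)=\Gamma_n(Z)$, Lemma~\ref{lem_saturated} shows that $\widetilde Z$ contains a connected component $\Lambda$ of $\rho^{-1}(u)$. We have $f_1(\widetilde Z)=\overline Z$, so \eqref{eq_factor} gives
\[
f_1(\Lambda\cap H_0)\subset Z^-\cap\varphi^{-n}(a).
\]
We conclude with Lemma~\ref{lem_count}.
\end{proof}

\section{Proof of Theorem~\ref{tm_rigid}}\label{sec4}

The degrees of $\varphi$ on the components of $Z^-$ are only controlled on average along a cycle, and the periods of the cycles are not bounded. So the comparison of the two previous sections gives information on frequencies. We define the \emph{frequency} of a cycle $(W_i^+\times W_i^-)$ in a closed subset $B\subset I^+\times I^-$ as the density of the periodic set $\{i\in\Z\,;\,W_i^+\times W_i^-\subset B\}$.

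\begin{lemma}\label{lem_frequency}
There is a closed subset $B\subsetneq I^+\times I^-$ such that, for every invariant subvariety $Z$ with $0<\dim Z<k$ and every component $Y$ of $\partial Z$, the cycle of $Y$ has frequency at least $1/(2s)$ in $B$.
\end{lemma}

\begin{proof}
Fix $n\geq1$ such that $N\leq d^{n/2}$, and set
\[
B:=\{(b,a)\in I^+\times I^-\,;\,(b,\varphi^{n-1}(a))\notin U_n\}.
\]
Let $(W_i^+\times W_i^-)$ be the cycle of $Y$, let $\ell$ be a period, and let $e_i\geq1$ be the degree of $\varphi^n:W_i^-\to W^-_{i+n}$. Since $\dim Z<k$, Lemma~\ref{lem_dim} gives $0\leq\dim Z^-\leq s-2$. Multiplying the relations \eqref{eq_degree} over a period, we get
\begin{equation}\label{eq_upper}
e_1\cdots e_\ell=d^{\,n\ell\dim Z^-}\leq d^{\,n\ell(s-2)}.
\end{equation}

Suppose that $W^+_{i+1}\times W^-_{i+1}\not\subset B$. Then a general point $(b,a)$ of $W^+_{i+1}\times W^-_{i+n}$ lies in $U_n$, and it lies in $\Gamma_n(Z)$ by Lemma~\ref{lem_cycle}. As $\varphi$ permutes the components of $Z^-$, the point $a$ has exactly $e_i$ preimages by $\varphi^n$ in $Z^-$. Proposition~\ref{prop_preimages} thus gives
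\begin{equation}\label{eq_lower}
e_i\geq d^{\,n(s-1)}/N\geq d^{\,n(s-3/2)}.
\end{equation}
If $\eta$ is the frequency of the cycle in $B$, then \eqref{eq_upper} and \eqref{eq_lower} imply that $(1-\eta)(s-3/2)\leq s-2$. Hence $\eta\geq1/(2s-3)\geq 1/(2s)$.
\end{proof}

An orbit that visits a closed set with positive frequency must enter a periodic subvariety of that set. This is the weak form of the dynamical Mordell--Lang conjecture, see \cite{Gignac,BGT}. We adapt its proof to obtain a uniform statement for cycles, whose two factors move in opposite directions.

\begin{lemma}\label{lem_recurrence}
For every closed subset $B\subsetneq I^+\times I^-$ and every $\varepsilon>0$, there is a closed subset $B^*\subsetneq I^+\times I^-$ that contains all the terms of every cycle whose frequency in $B$ is at least $\varepsilon$.
\end{lemma}

\begin{proof}
We argue by induction on $\dim B$, the case $B=\varnothing$ being trivial. After dividing $\varepsilon$ by the number of components of $B$, we may assume that $B$ is irreducible. For $j\geq1$, set
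\[
B_j:=B\cap(\id\times\varphi^j)^{-1}\bigl((\psi^j\times\id)(B)\bigr).
\]
Every cycle satisfies
\[
(\id\times\varphi^j)(W_i^+\times W_i^-)=W_i^+\times W^-_{i+j}=(\psi^j\times\id)(W^+_{i+j}\times W^-_{i+j}).
\]
So if its terms of indices $i$ and $i+j$ lie in $B$, then its term of index $i$ lies in $B_j$.

Assume first that $B_j\neq B$ for all $j$. In a periodic subset of $\Z$ of density at least $\varepsilon$, at least half of the gaps between consecutive elements have length at most $2/\varepsilon$. Hence a cycle with frequency at least $\varepsilon$ in $B$ has frequency at least $\varepsilon/2$ in $\bigcup_{j\leq2/\varepsilon}B_j$. This set has smaller dimension than $B$, and the induction hypothesis applies.

Assume now that $B_j=B$ for some $j$. As $\varphi$ and $\psi$ are finite, this means that
\begin{equation}\label{eq_B}
(\id\times\varphi^j)(B)=(\psi^j\times\id)(B).
\end{equation}
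The projections $B^\pm\subset I^\pm$ of $B$ then satisfy $\psi^j(B^+)=B^+$ and $\varphi^j(B^-)=B^-$. We claim that $B=B^+\times B^-$. Let $q:=\dim B$, let $L_\pm$ be the hyperplane classes of the factors $I^\pm$, and set $c_r:=B\cdot L_+^{q-r}\cdot L_-^{r}$. By considering general fibers of the two projections, we see that $c_r>0$ for $r=\dim B^-$ and for $r=q-\dim B^+$. The push-forwards of $[B]$ by $\id\times\varphi^j$ and by $\psi^j\times\id$ have multidegrees $d^{jr}c_r$ and $\delta^{j(q-r)}c_r$, and they are proportional by \eqref{eq_B}. Since $d^{jr}/\delta^{j(q-r)}$ is strictly increasing in $r$, only one of the numbers $c_r$ is nonzero. So $q=\dim B^++\dim B^-$, which proves the claim.

In particular, $B^+\neq I^+$ or $B^-\neq I^-$. Therefore
\[
B^*:=\Bigl(\,\bigcup_{0\leq i<j}\psi^i(B^+)\Bigr)\times\Bigl(\,\bigcup_{0\leq i<j}\varphi^i(B^-)\Bigr)
\]
is a proper closed subset. By periodicity, a cycle with one term in $B$ has all its terms in $B^*$.
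\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm_rigid}]
Let $B$ be given by Lemma~\ref{lem_frequency}, and let $B^*$ be given by Lemma~\ref{lem_recurrence} with $\varepsilon=1/(2s)$. Since $\Phi$ is surjective, so is
\[
(\beta,\alpha):H\setminus(I^+\cup I^-)\to I^+\times I^- .
\]
Hence there is a nonconstant homogeneous polynomial $Q$ that vanishes on $I^+\cup I^-\cup(\beta,\alpha)^{-1}(B^*)$.

Every irreducible component of a periodic closed set is a component of an invariant subvariety, namely the union of its iterates. So it suffices to consider an invariant subvariety $Z$ with $0<\dim Z<k$. If $Y$ is a component of $\partial Z$, the two lemmas give $W_Y^+\times W_Y^-\subset B^*$. By Lemma~\ref{lem_dim}, $(\beta,\alpha)$ maps $Y\setminus(I^+\cup I^-)$ into $W_Y^+\times W_Y^-$. So $Q$ vanishes on $Y$.
\end{proof}

\section{Proof of Theorem~\ref{tm_main}}\label{sec5}

We choose points that are close to infinity for a non-Archimedean absolute value. This idea is used by Xie \cite{XieA2} in dimension $2$. The notion of good reduction below and the escape estimate \eqref{eq_escape} go back to Kawaguchi \cite{Kawaguchi}. The difficulty is that the absolute value has to be chosen before the invariant subvariety.

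Let $K\subset\C$ be a subfield with an absolute value given by a discrete valuation, with valuation ring $\cO$ and residue field $\kappa$. Reduction modulo the maximal ideal is denoted by a bar. We say that the absolute value is \emph{good} if $f$, $f^{-1}$ and $Q$ have their coefficients in $\cO$, and if $\bar F_+$ and $\bar F_-$ have no common zero besides the origin over an algebraic closure of $\kappa$. We write $\|z\|:=\max_i|z_i|$.

\begin{proposition}\label{prop_criterion}
Assume that the absolute value is good. If $x\in K^k$ satisfies $\|x\|>1$ and $|Q(x)|=\|x\|^{\deg Q}$, then the forward orbit of $x$ is Zariski dense.
\end{proposition}

Let $z\neq0$ be a point with coordinates in a valued extension of $K$. Its \emph{direction} $\bar z$ is the reduction of $z/\lambda$, where $|\lambda|=\|z\|$. It is well defined up to a scalar. For a homogeneous polynomial $P$ over $\cO$, we have $\bar P(\bar z)=0$ if and only if $|P(z)|<\|z\|^{\deg P}$.

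The relations $F_\mp\circ F_\pm=0$ persist after reduction. So $\bar F_+(w)\neq0$ implies $\bar F_+^{\,n}(w)\neq0$ for all $n\geq1$, and the same holds for $\bar F_-$. In particular, the morphism $(\bar F_-^{\,n},\bar F_+^{\,n})$ vanishes only at the origin, hence it is finite. By induction on $n$, we also see that if $\|z\|>1$ and $\bar F_+(\bar z)\neq0$, then
\begin{equation}\label{eq_escape}
\|f^n(z)\|=\|z\|^{d^n}\quad\text{and}\quad f^n(z)\text{ has direction }\bar F_+^{\,n}(\bar z).
\end{equation}

\begin{lemma}\label{lem_vertical}
Assume that the absolute value is good. Let $Z$ be an invariant subvariety defined over $K$, and let $\cZ$ be its closure in $\P^k_\cO$. Then no irreducible component of the special fiber of $\cZ$ lies in the hyperplane at infinity.
\end{lemma}

\begin{proof}
Set $m:=\dim Z$. Let $J^\pm\subset\cO[z_1,\dots,z_k]$ be the homogeneous ideal of the polynomials that vanish on $\widehat{Z^\pm}$, and let $C^\pm\subset\A^k_\kappa$ be the cone defined by its reduction. By flatness, $\dim C^\pm=\dim\widehat{Z^\pm}$. So $\dim(C^+\times C^-)=m$. This is Lemma~\ref{lem_dim} if $m\geq1$, and it is clear if $m=0$.

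Suppose that a component $V$ of the special fiber lies at infinity. It has dimension $m$, so its cone $\widehat V\subset\A^k_\kappa$ has dimension $m+1$. Let $K'$ be the function field of a component of $\cZ$ containing $V$, endowed with an extension of the absolute value that is centered at the generic point of $V$. The tautological point $z\in Z(K')$ satisfies $\|z\|>1$, and a homogeneous polynomial over $\kappa$ that vanishes at $\bar z$ vanishes on $\widehat V$.

Let $P\in J^-$ be homogeneous and nonzero. We claim that $\bar P(\bar F_+^{\,n}(\bar z))=0$ for all large $n$. This is clear if $\bar F_+(\bar z)=0$, so we may assume that \eqref{eq_escape} holds. By \eqref{eq_cone}, $P\circ F_+$ vanishes on $\partial Z$. By the Nullstellensatz, some power of $P\circ F_+$ coincides on $Z$ with a polynomial over $K$ of smaller degree. Hence
\[
|P(F_+(w))|<\|w\|^{d\deg P}
\]
for every $w\in Z(K')$ of large enough norm. Taking $w=f^{n-1}(z)$ proves the claim.

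Since $J^-$ is finitely generated, we get $\bar F_+^{\,n}(\widehat V)\subset C^-$ for large $n$. In the same way, $\bar F_-^{\,n}(\widehat V)\subset C^+$ for large $n$. The finite morphism $(\bar F_-^{\,n},\bar F_+^{\,n})$ thus maps a variety of dimension $m+1$ into a variety of dimension $m$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_criterion}]
Let $Z_x$ be the closure of the forward orbit of $x$. It is defined over $K$, and $f(Z_x)\subset Z_x$. The decreasing sequence of closed sets $f^n(Z_x)$ is stationary and $f$ is invertible, so $f(Z_x)=Z_x$. Grouping the components of $Z_x$ by dimension, we find an invariant subvariety $Z\subset Z_x$ that is defined over $K$ and contains $x$. Assume that $Z\neq\C^k$.

Let $\mathcal H$ be the hyperplane at infinity of $\P^k_\cO$. Since $\|x\|>1$, the point $x$ specializes to the point $[\bar x]$ of $\cZ\cap\mathcal H$. Let $\cZ_1$ be a component of $\cZ$ through $[\bar x]$, and let $\mathcal Y$ be a component of $\cZ_1\cap\mathcal H$ through $[\bar x]$. By Krull's principal ideal theorem, $\mathcal Y$ has codimension $1$ in $\cZ_1$. If it were contained in the special fiber, it would be a component of it, which Lemma~\ref{lem_vertical} forbids. So $\mathcal Y$ is the closure of a subset of $\partial Z$. By Theorem~\ref{tm_rigid}, $Q$ vanishes on $\mathcal Y$, and therefore $\bar Q(\bar x)=0$. This contradicts $|Q(x)|=\|x\|^{\deg Q}$.
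\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm_main}]
As $I^+\cap I^-=\varnothing$, a power of each coordinate $z_i$ is a polynomial combination of the components of $F_+$ and $F_-$. Let $A\subset\C$ be a finitely generated $\Z$-algebra containing the coefficients of these combinations, those of $f$, $f^{-1}$ and $Q$, and the inverse of a nonzero coefficient of $Q$. After inverting one more element, we may assume that $A$ is normal. Let $K$ be its field of fractions. Only finitely many primes $p$ are invertible in $A$. For any other $p$, the localization of $A$ at a prime ideal minimal over $p$ is a discrete valuation ring. It defines a good absolute value on $K$, for which $|p|<1$ and $\bar Q\neq0$.

For such a prime $p$, with $p\geq2\deg Q$, set
\[
\Omega_p:=\{(a_0,\dots,a_k)\in\mathbb F_p^{k+1}\,;\,a_0=0,\ \bar Q(a_1,\dots,a_k)\neq0\}.
\]
The nonzero polynomial $\bar Q$ has at most $p^{k-1}\deg Q$ zeros in $\mathbb F_p^k$, so $\#\Omega_p\geq p^k/2$. If $(a_0,\dots,a_k)\in\Z^{k+1}$ reduces to a point of $\Omega_p$ and $a_0\neq0$, then Proposition~\ref{prop_criterion} shows that $(a_1/a_0,\dots,a_k/a_0)$ has a Zariski dense orbit.

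Let $\mathcal P$ be a finite set of such primes. By the Chinese remainder theorem, the vectors of $\Z^{k+1}$ that avoid $\Omega_p$ for every $p\in\mathcal P$ have density at most $\prod_{p\in\mathcal P}\bigl(1-\frac1{2p}\bigr)$. This product can be made arbitrarily small, since $\sum1/p$ diverges. The primitive vectors with $a_0>0$ parametrize $\Q^k$ and have positive density, so the first assertion follows.

Finally, a H\'enon--Sibony map over an algebraically closed field of characteristic zero is defined over a finitely generated subfield, which embeds in $\C$. The Zariski density of the orbit of a rational point is not affected by field extensions. This proves the second assertion.
\end{proof}

\begin{remark}\normalfont
If $u\in\Z^k$ and $Q(u)\neq0$, we may add $1/Q(u)$ to $A$. Then $u/p$ satisfies the hypothesis of Proposition~\ref{prop_criterion} for all but finitely many $p$, as announced in the introduction. On the other hand, the method needs a denominator, and it gives no information on the points of $\Z^k$.
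\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor_product}]
Let $X$ be the variety on which $g$ acts, and let $y\in X(\mathbf k)$ have a Zariski dense orbit. We may assume that $\dim X\geq1$. We use the familiar fact that $y$ cannot be algebraically related to more than $\dim X$ independent points.

Set $r:=\dim X+1$. The product $f_r$ of $r$ copies of $f$ is a H\'enon--Sibony map of $\A^{kr}$. By Theorem~\ref{tm_main}, some point $x=(x_1,\dots,x_r)$ has a dense orbit under $f_r$. Bell \cite{Bell} proved that, for an automorphism of an affine variety in characteristic zero, the set of times at which an orbit visits a closed subset is the union of a finite set and finitely many arithmetic progressions. For a dense orbit and a proper closed subset, no progression can occur, since finitely many iterates of that subset would then contain the orbit. So every infinite subset of the orbit of $x$ is dense in $\A^{kr}$.

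Let $V$ be a component of the closure of the orbit of $(x,y)$ under $f_r\times g$ that dominates $X$. It contains infinitely many points of this orbit, so it also dominates $\A^{kr}$. The coordinates of $\A^{kr}$ thus generate a subfield of $\mathbf k(V)$ whose transcendence degree over $\mathbf k(X)$ is at least
\[
kr-\dim X>(k-1)r .
\]
Hence, for some $j$, the coordinates of the $j$-th factor $\A^k$ are algebraically independent over $\mathbf k(X)$. This means that $V$ dominates $\A^k\times X$, so the orbit of $(x_j,y)$ under $f\times g$ is dense. The last assertion of the corollary follows by induction on the number of factors.
\end{proof}

\section{An example}\label{sec6}

Let $h(x,y):=(x^2+y,x)$, so that $h^{-1}(x,y)=(y,x-y^2)$. The map $f:=h\times h$ acts on $\C^4$ with coordinates $(x_1,y_1,x_2,y_2)$. Here
\[
I^+=\{x_1=x_2=0\},\qquad I^-=\{y_1=y_2=0\},\qquad d=\delta=s=t=2,
\]
and $\varphi$ and $\psi$ are the squaring maps of these two lines. The Jacobian of $f$ is $1$, and its first and third dynamical degrees are both equal to $2$. So none of the criteria of \cite{ABR,MW,MX} recalled in the introduction applies.

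For $n\in\Z$, the graph $Z_n$ of $h^n$ is an invariant surface. Every non-periodic point of $h$ has a dense orbit in $\C^2$, so the union of the surfaces $Z_n$ is dense in $\C^4$. Let us compute their points at infinity. For $n\geq1$, the points of $Z_n$ are the tuples $(u_1,u_0,u_{n+1},u_n)$ with
\begin{equation}\label{eq_example}
u_j^2=u_{j+1}-u_{j-1}\qquad(1\leq j\leq n).
\end{equation}
Put $R:=\max(|u_0|,|u_{n+1}|)$, for the usual modulus. Applying \eqref{eq_example} at an index where $|u_j|$ is maximal gives
\[
\max_{1\leq j\leq n}|u_j|\leq\max\bigl(2,\sqrt{2R}\bigr).
\]
Hence $\partial Z_n$ is the line $\{x_1=y_2=0\}$. The degree of $Z_n$ is then the number of solutions of \eqref{eq_example} for given $u_0$ and $u_{n+1}$, which is $2^n$ by B\'ezout's theorem. By symmetry, $\partial Z_n=\{x_2=y_1=0\}$ for $n\leq-1$.

The remaining graph $Z_0$ is the diagonal. Each periodic point $w$ of $h$ also gives two periodic planes, $\C^2\times\{w\}$ and $\{w\}\times\C^2$. All these surfaces, whose degrees and periods are unbounded, account for only five lines at infinity:
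\begin{gather*}
\{x_1=y_2=0\},\qquad\{x_2=y_1=0\},\qquad\{x_1=x_2,\ y_1=y_2\},\\
\{x_2=y_2=0\},\qquad\{x_1=y_1=0\}.
\end{gather*}
This is the behavior described by Theorem~\ref{tm_rigid}. The diagonal also shows that the condition on $Q(x)$ cannot be removed from Proposition~\ref{prop_criterion}: the orbit of $(1/p,1/p,1/p,1/p)$ is not dense for any prime $p$.

\end{document}
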